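\documentclass{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{dsfont}
\usepackage{enumitem}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{propo}{Proposition}
\newtheorem{theor}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{remar}{Remark}

\newcommand*\dd{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathds{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dist}{\operatorname{dist}}

\title{Lanford's theorem for a gas of hard spheres moving a massive piston}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We derive from Newton's laws the Boltzmann equation coupled with the motion of a massive piston. The gas consists of $N$ hard spheres in a three-dimensional tube. The piston is a flat wall, as heavy as the whole gas in order of magnitude, and it moves under the sole effect of the impacts. In the low density limit and on a short time interval, the empirical measure of the gas and the trajectory of the piston are close to a solution of the coupled system, up to an exponentially small probability. When the gas lies on one side of the piston and the initial datum is regular, we also prove that this solution is unique, so that the whole sequence converges.\\
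The proof rests on two new tools: a parametrization of the trajectories, based on the translations parallel to the wall, in which the feedback of the piston is stable; and a control of the particles escaping this parametrization, which requires no a priori bound on the marginals.
\end{abstract}

\tableofcontents

\section{Introduction}

The passage from the reversible mechanics of molecules to the Boltzmann equation was made rigorous by Lanford \cite{Lanf}, in the scaling proposed by Grad. His proof was later completed and made quantitative (see \cite{CeIP} and \cite{GSRT}), and it has been recast as a cluster expansion by Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. Leaving aside the technical assumptions, the result reads as follows in dimension three.

\begin{theor}[Lanford's theorem]
Let $N$ hard spheres of diameter $\eps$, with $N\eps^2=1$, be initially almost independent, with a continuous common density $f_0$ bounded by a Maxwellian. Then, on a short time interval, their empirical measure converges as $N\to+\infty$ to the solution with initial datum $f_0$ of
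\begin{equation}\label{Boltz}
\partial_tf+v\cdot\nabla f=Q(f,f),\qquad Q(f,f)(v)=\int_{\R^3\times\mathbb S^2}\big[f(v')f(v_*')-f(v)f(v_*)\big]\big((v-v_*)\cdot\omega\big)_+\dd v_*\dd\omega .
\end{equation}
\end{theor}

Without boundaries, Deng, Hani and Ma \cite{DeHM} have extended this theorem to the whole lifespan of a regular solution, and long time results are now also available for short-range potentials \cite{OpAI,DeJW}. With a boundary, detailed derivations are due to Dolmaire \cite{Dolm}, for the half-space with specular reflection, and to Le Bihan \cite{LeBi}, for a slab with random reflection. In both works the wall is at rest, and the gas has no effect on it.

The simplest system in which a gas does mechanical work on its container is the adiabatic piston, whose microscopic description appears in Lieb's list of problems \cite{Lieb}. Chernov, Lebowitz and Sinai \cite{ChLS} obtained its macroscopic dynamics for an ideal gas, that is, for particles which do not collide with each other. The kinetic models of friction studied by Caprino, Marchioro and Pulvirenti \cite{CaMP} are collisionless as well. For hard spheres, Bodineau, Gallagher and Saint-Raymond \cite{BoGS} treated a microscopic massive particle in a gas at equilibrium. We know of no derivation of the nonlinear Boltzmann equation in a domain whose boundary is moved by the gas. This is the object of Theorem \ref{Main} and Theorem \ref{OneSide} below.

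The difficulty is that the piston couples all the particles. Its fluctuations are expected to be of order $N^{-1/2}=\eps$, and a displacement of this order changes which spheres collide. One cannot then compare the system with a gas having the same initial configuration and a prescribed wall. Besides, the BBGKY hierarchy loses a derivative with respect to the velocity of the piston.

A flat wall acts only on the normal components, so that collisions can be controlled through the directions parallel to it, once the grazing velocities and the collisions near the wall have been cut off, as they are in the control of the recollisions in \cite{Dolm}. For a moving wall this observation has a converse: a group of spheres can be translated parallel to the piston without any effect on it. We use these translations to trade the tangential positions for the collision angles. In the new variables, a cluster of spheres depends in a stable way on the path of the piston. This path can then be frozen, with a precision much finer than $\eps$, at a cost which is subexponential in $N$.

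\section{From the dynamics of the particles to the limiting system}

\subsection{The hard sphere dynamics with a piston}

\paragraph*{The notations.}
The gas fills the tube $\Omega=\R\times\T^2$, where $\T^2=\R^2/\Z^2$. A position is written $(x,y)$ and a velocity $v=(v^1,v^\perp)$. We call $x,v^1$ the normal components and $y,v^\perp$ the tangential ones. There are $N$ spheres of diameter $\eps$ and mass $1/N$, with $N\eps^2=1$. The piston has a fixed mass $M>0$, a position $X^\eps(t)$ and a velocity $V^\eps(t)$. By Galilean invariance we take $X^\eps(0)=V^\eps(0)=0$. The thickness of the piston is removed by translating each side: the centres are reflected when $x_i=X^\eps$, and spheres lying on opposite sides do not interact.

\paragraph*{The collisions and the bounces.}
The motion is free between the impacts. When the centre of $j$ is at $\eps\omega$ from the centre of $i$, with $\omega\in\mathbb S^2$ and $(v_i-v_j)\cdot\omega>0$, the velocities become
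\begin{equation}\label{Scat}
v_i'=v_i-\big((v_i-v_j)\cdot\omega\big)\omega,\qquad v_j'=v_j+\big((v_i-v_j)\cdot\omega\big)\omega .
\end{equation}
When a sphere bounces against the piston at time $\tau$, its tangential velocity is unchanged. The total momentum is conserved and the relative normal velocity is reversed, so that, with $V=V^\eps$,
\begin{equation}\label{Refl}
v^1(\tau^+)=V(\tau^-)+V(\tau^+)-v^1(\tau^-).
\end{equation}
The kinetic energy is conserved too. In the variables $(x_i-X^\eps,y_i)$, this system is a billiard in a domain with piecewise smooth boundary. For almost every initial configuration it is therefore defined for all times, with binary, transversal and non simultaneous impacts, finite in number on bounded time intervals (see \cite{Alex} and \cite[Chapter 6]{CoFS}).

\paragraph*{The initial data.}
Let $f_0$ be a probability density on $\Omega\times\R^3$, continuous on $\{x\neq0\}$. Let $F_N$ be the density of the initial configuration, supported by the configurations without overlap. We assume that, for some $A,\beta>0$,
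\begin{equation}\label{Hyp}
f_0(x,y,v)\leq\bar f(x,v):=Ae^{-\beta(x^2+|v|^2)},\qquad F_N\leq e^{o(N)}f_0^{\otimes N}.
\end{equation}
This covers independent particles conditioned not to overlap, since the conditioning event has probability at least $(1-CN\eps^3)^N$. We study the empirical measure $\mu^\eps_t=\frac1N\sum_i\delta_{(x_i,y_i,v_i)(t)}$.

\subsection{The transport with a prescribed wall}

Set $a_i=1+x_i(0)^2+|v_i(0)|^2$. By the exponential Markov inequality, there is $E=E(A,\beta)$ such that $\sum_ia_i\leq EN$ with probability at least $1-e^{-N}$ for $N$ large. On this event, $\frac1N\sum_i|v_i(t)|^2\leq E$ for all $t$. Write $V^\eps=J^{\eps,+}-J^{\eps,-}$, where the nondecreasing functions $J^{\eps,\pm}$ collect the impacts from the left and from the right. Each $MJ^{\eps,\pm}$ is, up to its sign, the change of momentum of the gas on one side. Hence
$$
J^{\eps,+}+J^{\eps,-}\leq\Theta:=4\sqrt E/M .
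$$

\begin{defin}[Walls]
Let $0<T\leq1$. A \emph{wall} is a pair $\gamma=(J^+,J^-)$ of distribution functions of nonnegative measures on $[0,T]$, such that $J:=J^++J^-\leq\Theta$. We set $V=J^+-J^-$, $V(0^-)=0$ and $X(t)=\int_0^tV$. The set $\Gamma$ of walls is compact and metrizable for the weak convergence of the two measures. The wall $(J^{\eps,+},J^{\eps,-})$ is denoted $\gamma^\eps$.
\end{defin}

For $\gamma\in\Gamma$, let $S_{t,s}$ be the flow of one particle which moves freely and is reflected by the rule \eqref{Refl} when $x=X$. A straight piece of trajectory is called a \emph{flight}. We set $h_t(v)=1+|v-V(t)e_1|^2$, where $e_1=(1,0,0)$.

\begin{lemma}[Definition of the transport almost everywhere]\label{Transp}
Almost every trajectory has finitely many bounces, all transversal and at continuity times of $J$. The flow preserves the Lebesgue measure, and the reflection preserves the flux measure $|v^1-V(\tau)|\dd\tau\dd y\dd v$. Along any trajectory, $e^{-J(t)}h_t(v(t))$ is nonincreasing.
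\end{lemma}

The proof is given in Appendix \ref{AppA}. The last assertion also holds for the sum of the $h_t$ over a group of spheres colliding only with each other, since \eqref{Scat} preserves this sum.

\subsection{The Boltzmann equation coupled with Newton's law}

The expected limit consists of \eqref{Boltz} for $x\neq X(t)$, of the specular condition $f(t,X,y,v)=f(t,X,y,2V-v^1,v^\perp)$ on each face of the piston, and of
\begin{equation}\label{Newton}
M\dot V=2\int_{v^1>V}(v^1-V)^2f(t,X^-,y,v)\dd y\dd v-2\int_{v^1<V}(v^1-V)^2f(t,X^+,y,v)\dd y\dd v .
\end{equation}

\begin{defin}[Solution of the piston problem]\label{Sol}
Let $C_0,\lambda>0$. A \emph{solution} on $[0,T]$ is a pair $(V,f)$, where $V$ is continuous, of bounded variation and vanishes at $0$, and $0\leq f\leq C_0e^{-\lambda(x^2+|v|^2)}$, such that for every $t$ and almost every $z$
\begin{equation}\label{Duh}
f(t,S_{t,0}z)=f_0(z)+\int_0^tQ(f,f)(s,S_{s,0}z)\dd s,
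\end{equation}
where $S$ is the flow associated with $V$, and
\begin{equation}\label{Mom}
MV(t)+\int v^1f(t)=\int v^1f_0 .
\end{equation}
\end{defin}

Let us integrate the variation of $v^1f$ along the characteristics. The collision term does not contribute, and each bounce changes $v^1$ by $-2(v^1-V)$. By Lemma \ref{Transp}, \eqref{Mom} is thus equivalent to \eqref{Newton}, the boundary values being taken along the characteristics. In particular $V$ is Lipschitz.

\section{Introduction of the collision trees}

In this section the wall $\gamma\in\Gamma$ is prescribed. The trees below are a version of the signed clusters of \cite{BGSS}, taken modulo tangential translations. Two particles may then be joined when their normal coordinates cross, as in the one-dimensional model of \cite{CaPu}.

\subsection{The trees and their measure}

\begin{defin}[Trees]
Let $\eps\geq0$. A \emph{$(\gamma,\eps)$-tree} $\theta$ of size $k$ consists of initial states $(x_i,v_i)\in\R\times\R^3$, $1\leq i\leq k$, and of a tree graph on $\{1,\dots,k\}$. Each edge $e=\{i<j\}$ is either \emph{real} or \emph{virtual}, and carries a time $t_e\in(0,T)$ and an angle $\omega_e\in\mathbb S^2$. The times are distinct.\\
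The particles follow the flow $S$, with finitely many bounces. At time $t_e$ the velocities of $i$ and $j$ are changed by \eqref{Scat} if $e$ is real, and are left unchanged otherwise. We require that, at time $t_e^-$, these two particles lie strictly on the same side of the wall, with
$$
x_j-x_i=\eps\omega_e^1,\qquad v_i^1\neq v_j^1,\qquad (v_i-v_j)\cdot\omega_e>0 .
$$
The tangential positions $y_i(t)\in\R^2$ are defined by $\dot y_i=v_i^\perp$, $y_1(0)=0$ and $y_j(t_e)-y_i(t_e)=\eps\omega_e^\perp$.
\end{defin}

The particle $1$ is the \emph{root}. The edges and the bounces are the \emph{events} of $\theta$. A tree is \emph{real} if all its edges are. We denote by $t(\theta)$ the time of the latest edge, with $t(\theta)=0$ if $k=1$, and we set $a(\theta)=\sum_ia_i\geq k$. Deleting the latest edge leaves two trees, each continued up to $T$, called the \emph{parents} of $\theta$. Iterating, we obtain its \emph{ancestors}.

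Given the initial states and the angles, the times $t_e$ can take only countably many values. We define the measure
\begin{equation}\label{Nu}
\nu^{\gamma,\eps}=\sum_{k\geq1}\frac1{k!}\sum_{\text{graphs, types}}\ \sum_{(t_e)}\ \prod_{i=1}^k\bar f(x_i,v_i)\dd x_i\dd v_i\prod_{e=\{i<j\}}\frac{(v_i-v_j)\cdot\omega_e}{|v_i^1-v_j^1|}\dd\omega_e ,
\end{equation}
the velocities in the last product being taken at $t_e^-$. A $(\gamma,0)$-tree is simply called a tree, and we write $\nu=\nu^{\gamma,0}$. The following formula converts the sums over the times into integrals.

\begin{lemma}[Counting the crossings]\label{Cross}
Consider two finite measures on paths $(x(t),v(t))$ made of finitely many flights, each path being defined on a subinterval of $[0,T]$. Assume that their marginals at each time $t$ have densities $F_1(t)$ and $F_2(t)$. For $u\in\R$ and $\Psi\geq0$,
$$
\iint\sum_t\frac{\Psi(t,x_1,v_1,v_2)}{|v_1^1-v_2^1|}=\int\Psi(t,x,v_1,v_2)F_1(t,x,v_1)F_2(t,x+u,v_2)\dd t\dd x\dd v_1\dd v_2 ,
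$$
where the sum runs over the transversal solutions of $x_2(t)=x_1(t)+u$ which are interior to flights. The identity persists if the paths carry bounded weights, continuous in time.\\
Assume moreover $F_2\leq G(v)$. Then, for any fixed first path, the integral of the sum over the second path is at most $\int\Psi G(v_2)\dd t\dd v_2$. The bounces of the second family at times in a set $\mathcal B$ have total measure at most $\int_{\mathcal B}\int|v^1-V(\tau)|G(v)\dd v\dd\tau$.
\end{lemma}

\begin{propo}[A priori bound on the trees]\label{Apriori}
There exist $T_0,C_0>0$ and $0<\lambda\leq\beta$, depending only on $A,\beta,M$, such that for $t\leq T\leq T_0$, $\gamma\in\Gamma$ and $0\leq\eps\leq1$, the measure
$$
\int_{t(\theta)\leq t}e^{2\lambda a(\theta)}\sum_i\delta_{(x_i(t),v_i(t))}\dd\nu^{\gamma,\eps}(\theta)
$$
has a density bounded by $C_0e^{-\lambda(x^2+|v|^2)}$. In particular $\int e^{2\lambda a}\dd\nu^{\gamma,\eps}\leq C$.
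\end{propo}

These two results are proved in Appendices \ref{AppA} and \ref{AppB}. From now on $C_0$ and $\lambda$ are the constants of Proposition \ref{Apriori}.

Let us note some consequences. By \eqref{Nu}, a property which holds for almost every tree holds for the ancestors of almost every tree. By Lemma \ref{Cross}, the time and the outgoing state of a particle at an edge have an absolutely continuous law. Lemma \ref{Transp} then shows that adding an edge almost always produces a tree, and that almost every tree has only transversal bounces. Finally, almost every tree has no event in a given negligible set of times, and no edge simultaneous with another event.

\subsection{An explicit formula for the solution with a prescribed wall}

A tree is placed in $\Omega$ by choosing the initial tangential position $y\in\T^2$ of its root. We write $z_i(t)=(x_i(t),y+y_i(t),v_i(t))$, and
$$
W(\theta,y)=\prod_i\frac{f_0(z_i(0))}{\bar f(x_i(0),v_i(0))}\in[0,1],\qquad
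\dd\sigma=(-1)^{\#\{\text{virtual edges}\}}\,W(\theta,y)\dd\nu(\theta)\dd y .
$$

\begin{propo}[Tree expansion of the solution]\label{Formula}
One has $\sigma(1)=1$. The measure $f^\gamma(t)=\int\sum_i\delta_{z_i(t)}\dd\sigma$ is weakly continuous in $t$. Its density satisfies \eqref{Duh} and $|f^\gamma|\leq C_0e^{-\lambda(x^2+|v|^2)}$.
\end{propo}

\begin{proof}[Proof of Proposition \ref{Formula}]
Changing the type of the latest edge preserves $\nu$ and $W$, and it does not alter the motion before this edge. So the trees of size $k\geq2$ cancel in $\sigma(1)$, and the trees with $t(\theta)>t$ cancel in $f^\gamma(t)$. The bound then follows from Proposition \ref{Apriori}. The continuity holds because almost every tree has no event at a given time.

Let $\psi$ be a test function and $\psi_s=\psi\circ S_{t,s}$. In $\langle\psi,f^\gamma(t)\rangle$, for $k\geq2$, the same cancellation removes every particle but the two which are joined by the latest edge. We split the tree at this edge, and we take the common tangential position of the two particles as an integration variable in place of $y$. The weight $W$ factorizes, and Lemma \ref{Cross} gives
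$$
\langle\psi,f^\gamma(t)\rangle=\langle\psi_0,f_0\rangle+\int_0^t\!\!\int\big((v-v_*)\cdot\omega\big)_+\big[\psi_s(v')-\psi_s(v)\big]f^\gamma(s,v)f^\gamma(s,v_*)\dd\omega\dd v_*\dd v\dd x\dd y\dd s,
$$
all the functions being evaluated at $(x,y)$. This is the weak form of \eqref{Duh}.
\end{proof}

\subsection{The control of the recollisions in the tangential directions}

The next lemma plays the role of the Shooting Lemma of \cite{GSRT} and \cite{Dolm}. It involves only the tangential motion, so that the bounces do not appear in it.

\begin{lemma}[Tangential Shooting Lemma]\label{Shoot}
For $\nu$-almost every tree, the relation $y_i(s)-y_j(s)\in\Z^2$, with $i\neq j$ and $s\in[0,T]$, holds only if $\{i,j\}$ is an edge $e$ and $s=t_e$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Shoot}]
We argue by induction on the size. Let the latest edge join $i\in\theta_1$ to $j\in\theta_2$ at time $t$. One may rotate all the vectors $v_m^\perp$ and $\omega_e^\perp$ of $\theta_2$, or add the same vector $u\in\R^2$ to all its tangential velocities. These operations preserve the negligible sets of $\nu$. They leave the normal motion unchanged, and hence also the time $t$.

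Place the parents so that $y_i(t)=y_j(t)$. For $l\in\theta_1$ and $m\in\theta_2$, set $p(s)=y_l(s)-y_m(s)$. If $m=j$ and $l\neq i$, then $p(t)\notin\Z^2$ by induction. If $m\neq j$, then $y_m(t)-y_j(t)\neq0$ by induction, so that $p(t)\notin\Z^2$ for almost every rotation. Next, the addition of $u$ replaces $p(s)$ by $p(s)-(s-t)u$. A meeting at a time $s\neq t$ thus forces $u$ to lie on one of countably many locally Lipschitz curves of the plane, which is a negligible set. This settles the case of a virtual edge.

If the edge is real, only the motions of $i$ and $j$ after $t$ are different, and all the tangential motions are straight after $t$. Under the measure $((v_i-v_j)\cdot\omega)_+\dd\omega$, each of the vectors $v_i'$, $v_j'$ and $v_i'-v_j'$ is uniformly distributed on a sphere. Its tangential projection is then absolutely continuous. A new meeting forces one of these projections to lie in a countable union of lines, which concludes the proof.
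\end{proof}

\section{The main result: the convergence towards the solutions of the piston problem}

We denote by $d(\mu,\mu')$ the supremum of $\langle\varphi,\mu-\mu'\rangle$ over the functions $\varphi$ on $\Omega\times\R^3$ which are $1$-Lipschitz and bounded by $1$.

\begin{theor}[Lanford's theorem with a massive piston]\label{Main}
There exists $T_1>0$, depending only on $A,\beta,M$, such that the following holds under the assumption \eqref{Hyp}. For $T\leq T_1$, the set $\mathcal S$ of the solutions on $[0,T]$, in the sense of Definition \ref{Sol}, is not empty. For every $\delta>0$ there is $c>0$ such that, for $N$ large enough and $N\eps^2=1$,
$$
\mathbb P\Big(\inf_{(V,f)\in\mathcal S}\ \sup_{0\leq t\leq T}\big[\,|V^\eps(t)-V(t)|+d(\mu_t^\eps,f(t))\,\big]>\delta\Big)\leq e^{-cN}.
$$
\end{theor}

\begin{remar}
The gas may lie on both sides of the piston and be far from equilibrium. No symmetry of $f_0$ is assumed, and no velocity is excluded, so that there is no bound on the number of bounces of a particle. The dynamics is purely deterministic.
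\end{remar}

Up to Section \ref{End} we fix $\gamma\in\Gamma$, and we denote by $\Gamma_r$ the open ball of centre $\gamma$ and radius $r$. We shall prove that on the event
$$
\mathcal E=\Big\{\sum_ia_i\leq EN,\ \gamma^\eps\in\Gamma_r\Big\}
$$
the gas is close to $f^\gamma$, up to an exponentially small probability. Three small parameters $\eta$, $\zeta$ and $r$ are chosen in this order. The symbol $o(1)$ denotes a quantity which tends to $0$ with $r$ and $\eps$, when $\gamma,\eta,\zeta$ are fixed, uniformly in all the other variables. We write $o(\eps)$ for $\eps\,o(1)$. The constants $C$ depend only on $A,\beta,M$, while the constants $C_\eta$ may depend on $\eta$ too.

\subsection{Simplification of the trees thanks to cut-offs}

Let $(s_n)_{n\geq1}$ be the jump times of $J$. The set
$$
\mathcal T_\eta=\{t\in[\eta,T-\eta]\ /\ |t-s_n|\geq2^{-n}\eta\text{ for all }n\}
$$
is compact, and $J$ is continuous at each of its points. It increases to a set of full measure as $\eta$ decreases to $0$.

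\begin{defin}[Regular trees and regular crossings]\label{Reg}
A real tree $\theta$ is \emph{regular} if:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $a(\theta)\leq1/\eta$, and there are at most $1/\eta$ bounces;
\item the events occur in $\mathcal T_\eta$, and each edge is at a time distance at least $\eta$ from the other events;
\item $|v^1-V|\geq\eta$ at each bounce, while $|v_i^1-v_j^1|\geq\eta$ and $(v_i-v_j)\cdot\omega_e\geq\eta$ at each edge;
\item for all $t$, $|x_i(t)-X(t)|\geq\eta\min(1,\dist(t,\{\text{bounce times of }i\}))$ and, for $i\neq j$, $\dist(y_i(t)-y_j(t),\Z^2)\geq\eta\min(1,|t-t_{\{i,j\}}|)$, where $t_{\{i,j\}}=+\infty$ if $\{i,j\}$ is not an edge.
\end{enumerate}
We denote by $\G$ the set of the real trees which are regular together with all their ancestors.\\
For $\theta,\theta'\in\G$, a \emph{regular crossing} is a triple $(i,j,s)$, with $i\in\theta$ and $j\in\theta'$, such that $x_i(s)=x_j(s)$, $|v_i^1(s)-v_j^1(s)|\geq\zeta$, and $s$ is at a distance at least $\zeta$ from $0$, from $T$ and from the events of the two trees.
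\end{defin}

Two trees of $\G$ have at most $C_\eta$ regular crossings. By Lemma \ref{Shoot} and the consequences of Proposition \ref{Apriori} listed above, almost every real tree belongs to $\G$ for $\eta$ small enough. Therefore
\begin{equation}\label{Vartheta}
\vartheta(\eta):=\int_{\theta\text{ real},\ \theta\notin\G}e^{\lambda a(\theta)}\dd\nu(\theta)\underset{\eta\to0}{\longrightarrow}0 .
\end{equation}

\subsection{The stability of the regular trees}

We now change the wall while keeping the \emph{angles} fixed. Two flights are compared as affine functions of time, tangential components included.

\begin{lemma}[Stability at the macroscopic scale]\label{Macro}
Let $r$ and $\eps$ be small enough. For $\gamma'\in\Gamma_{2r}$ and $\theta\in\G$, there is a unique $(\gamma',\eps)$-tree $\theta[\gamma']$ with the same initial states, graph and angles as $\theta$, in which each particle undergoes the same succession of events, at times differing by $o(1)$. The corresponding flights differ by $o(1)$, and the densities in \eqref{Nu} have a ratio $1+o(1)$. Spheres of diameter $\eps$ following $\theta[\gamma']$ in $\Omega$ have no contact other than the edges.
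\end{lemma}

\begin{proof}[Proof of Lemma \ref{Macro}]
Let $X',V'$ be associated with $\gamma'$. As $r\to0$, $X'$ tends uniformly to $X$. Since $\mathcal T_\eta$ is a compact set of continuity points of $J$, the supremum of $|V'(t^\pm)-V(\tau)|$ over $\tau\in\mathcal T_\eta$ and $|t-\tau|\leq s$ tends to $0$ with $s$ and $r$.

Take the events in chronological order. By (iii), if the incoming flights are perturbed by $o(1)$, the event occurs exactly once, at a time perturbed by $o(1)$. The outgoing flights are then perturbed by $o(1)$ as well. There are at most $2/\eta$ events. The claim on the densities follows from (iii). Condition (iv) excludes any other bounce, and any other contact except for the pair $e$ near $t_e$. There, by (ii), the two spheres move in straight lines before and after the collision, so that they touch only once.
\end{proof}

To locate the spheres we need a precision finer than $\eps$. Set $\ell=\eps^{3/2}$, and define the \emph{frozen wall} $\bar\gamma$ by
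$$
\bar J^\pm(t)=\ell\,\big\lfloor\ell^{-1}J^{\eps,\pm}\big(\ell\lfloor t/\ell\rfloor\big)\big\rfloor .
$$
These are monotone sequences with $O(1/\ell)$ terms and $O(1/\ell)$ levels. Hence $\bar\gamma$ takes at most $e^{C/\ell}=e^{o(N)}$ values. On $\mathcal E$ and for $\eps$ small, $\bar\gamma\in\Gamma_{2r}$, and
\begin{equation}\label{Round}
\bar J^\pm(t)\leq J^{\eps,\pm}(t)\leq\bar J^\pm(t+\ell)+\ell\quad(t\leq T-\ell),\qquad\sup|X^\eps-\bar X|\leq C\ell .
\end{equation}
We write $\bar\theta=\theta[\bar\gamma]$, with trajectories $\bar x_i,\bar y_i,\bar v_i$. By Lemma \ref{Macro}, the image of $\nu|_\G$ under $\theta\mapsto\bar\theta$ is at most $2\nu^{\bar\gamma,\eps}$. \emph{Proposition \ref{Apriori} thus applies to the frozen trajectories, with a constant independent of the cut-offs.}

A time $\tau$ is called \emph{calm} if the measure $\dd\bar J$ gives to $[\tau-s,\tau+s]$ a mass at most $s|\log\eps|$, for all $s\geq\ell$. By the maximal inequality, the other times form a set of measure at most $C/|\log\eps|$. A tree is \emph{admissible} if it belongs to $\G$, if its parents (when there are any) are admissible, and if the bounces of $\bar\theta$ after its latest edge occur at calm times. Let $\mathcal N$ be the set of the real trees which are not admissible, and which have either size one or two admissible parents. The last assertion of Lemma \ref{Cross} gives
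\begin{equation}\label{NonAdm}
\int_{\mathcal N}e^{\lambda a}\dd\nu\leq\vartheta(\eta)+o(1).
\end{equation}

\begin{lemma}[Stability at the microscopic scale]\label{Micro}
On $\mathcal E$, if $\theta$ is admissible, the flights and the event times of $\theta[\gamma^\eps]$ and of $\bar\theta$ differ by $o(\eps)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Micro}]
All the bounces of $\bar\theta$ occur at calm times. Assume that, before an event, the normal positions and the velocities of the flights differ by at most $\Delta\geq\ell$. By transversality and \eqref{Round}, the two event times differ by at most $C_\eta\Delta$. At an edge the angle is the same in both trees, so the outgoing flights differ by at most $C_\eta\Delta$. At a bounce, \eqref{Round} and the calmness show that the values of $V^\eps$ and $\bar V$ entering \eqref{Refl} differ by at most $C_\eta|\log\eps|\Delta$. The final error is then at most $(C_\eta|\log\eps|)^{2/\eta}\eps^{3/2}=o(\eps)$. The tangential positions are obtained from the velocities and the times, so they obey the same bound.
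\end{proof}

\subsection{The decomposition into good and bad particles}

On $\mathcal E$, we follow the true trajectory forward in time. A \emph{cluster} is a connected component of the graph of the past collisions between spheres. At time $0$, a particle is \emph{good} if its tree of size one is admissible, and \emph{bad} otherwise. A good cluster carries an admissible tree $\theta$. By Lemma \ref{Macro}, it moves as $\theta[\gamma^\eps]$ until it meets another cluster. We then proceed as follows.
\begin{itemize}[leftmargin=*]
\item If the other cluster is bad, all the particles of $\theta$ become bad.
\item Suppose that the other cluster is good, with tree $\theta'$, and that $i\in\theta$ and $j\in\theta'$ collide at time $t$ with angle $\omega$. We look for a regular crossing $(i,j,s)$ with $|t-s|\leq\zeta/2$; then in fact $|t-s|=o(1)$. If there is one, and if joining $\theta$ to $\theta'$ by the real edge $(s,\omega)$ gives an admissible tree, the union is good and carries this tree. Otherwise both clusters become bad.
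\end{itemize}
Bad particles remain bad. The labels are thus partitioned into \emph{blocks} of four types:
\begin{itemize}[leftmargin=*]
\item[(G)] a cluster which is good at time $T$;
\item[(S)] a single particle which is bad at time $0$;
\item[(P)] a pair of good clusters which become bad by colliding together;
\item[(A)] a good cluster which is absorbed by a bad one.
\end{itemize}
Let $B$ be the sum of the $a_i$ over the particles which are bad at time $T$, and let $n=\lceil B\rceil$.

Fix a $1$-Lipschitz function $\varphi$ bounded by $1$, an interval $I\subset[0,T]$ and $0<\alpha\leq\lambda/2$. For any tree we set
$$
\Phi(\theta,y)=\alpha\sum_i\sup_{t\in I}\varphi(z_i(t)).
$$
In a block of type (G), $y$ is the true initial tangential position of the particle with the smallest label. The central estimate is the following.

\begin{propo}[Exponential estimate near a given wall]\label{Master}
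There is $T_1=T_1(A,\beta,M)\leq T_0$ such that, for $T\leq T_1$ and $\kappa>0$, one can choose $\eta,\zeta,r$ so that for $\eps$ small enough
$$
\mathbb E\Big[\ind_{\mathcal E}\exp\Big(\sum_{\mathrm{(G)}}\Phi(\theta,y)+\frac\lambda2B\Big)\Big]\leq\exp\Big(N\big[\sigma(e^\Phi)-1+\kappa\big]\Big).
$$
\end{propo}

The next three subsections prepare its proof.

\subsection{The control of the bad particles}

Consider two spheres with given motions, one of which is translated by a vector of $\T^2$. If they move in straight lines with $v_i^1\neq v_j^1$, the translations which lead to a collision are parametrized by the angle, with area element
\begin{equation}\label{Area}
\eps^2\,\frac{((v_i-v_j)\cdot\omega)_+}{|v_i^1-v_j^1|}\dd\omega .
\end{equation}
In general, the translations giving a contact at time $t$ form a moving circle of radius at most $\eps$. The area it sweeps, counting the first contacts at times in a set $D$, is at most
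\begin{equation}\label{Sweep}
2\pi\eps\int_D|v_i-v_j|\,\ind_{|x_i-x_j|\leq\eps}\dd t .
\end{equation}

The \emph{shadow} of a block of type (A) is the area of the set of the translations of this cluster which, all the motions being otherwise unchanged, would have brought it into contact with a bad particle after its latest edge and before its actual absorption. For a block of type (P), we translate the second cluster (the one whose smallest label is larger). The shadow is then the area of the translations which would have made the two clusters collide and become bad, after their latest edges and before their actual collision.

\begin{lemma}[Control of the shadows]\label{Shadow}
Fix $\bar\gamma$ and $n$. The integrals below are taken over the admissible trees.
\begin{enumerate}[leftmargin=*]
\item There is a function $u_P(\theta,\theta')$ which bounds the shadow of any block of type (P), and such that
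$$
I_P:=N\iint e^{\lambda a(\theta)+\lambda a(\theta')}u_P\dd\nu\dd\nu\leq C\vartheta(\eta)+C_\eta\zeta+o(1).
$$
\item There is a family of $e^{o(N)}$ functions $u_A(\theta)$, each satisfying
$$
I_A:=\int e^{\lambda a(\theta)}u_A\dd\nu\leq CT\,\frac nN+o(1),
$$
such that, for each trajectory in $\mathcal E$ with these values of $\bar\gamma$ and $n$, one of them bounds the shadows of all the blocks of type (A).
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Shadow}]
\textbullet\ We start with the first point. Consider the collisions associated with a regular crossing. By \eqref{Area} and Lemma \ref{Macro}, their area is at most $\eps^2$ times the sum over these crossings of
$$
\int\ind_{\text{the union is not admissible}}\,\frac{((v_i-v_j)\cdot\omega)_+}{|v_i^1-v_j^1|}\dd\omega+o(1),
$$
computed with the velocities of $\theta$ and $\theta'$. By \eqref{Nu} and \eqref{NonAdm}, they contribute at most $C\vartheta(\eta)+o(1)$ to $I_P$.

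Any other contact between $i$ and $j$ occurs in the set $D$ of the times at which $|\bar v_i^1-\bar v_j^1|\leq3\zeta$, or which lie within $3\zeta$ of $0$, of $T$ or of an event of one of the trees. By \eqref{Sweep} and Lemma \ref{Micro}, these contacts have an area at most
$$
C_\eta\,\eps\sum_{i,j}\int_{D\cap\{t>t(\bar\theta),\,t>t(\bar\theta')\}}\ind_{|\bar x_i-\bar x_j|\leq2\eps}\dd t+o(\eps^2).
$$
Fix $\theta$, $i$ and $t$. By Proposition \ref{Apriori}, the pairs $(\theta',j)$ such that $|\bar x_i-\bar x_j|\leq2\eps$ have weighted measure at most $C\eps$. This becomes $C\eps\zeta$ if in addition $|\bar v_i^1-\bar v_j^1|\leq3\zeta$. The times near $0$, $T$ and the events of $\theta$ have measure at most $C_\eta\zeta$, and the events of $\theta'$ are treated symmetrically. Since $N\eps^2=1$, the contribution to $I_P$ is at most $C_\eta\zeta+o(1)$. The sum of the two bounds defines $u_P$.

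\textbullet\ We turn to the second point. We know nothing about the motion of the bad particles, which may depend, through the piston, on the tree they are going to absorb. We shall freeze their density by sampling it, as in Maurey's empirical method \cite{Pisi}. Let
$$
m(\dd t,\dd x)=\sum_{j\text{ bad at time }t}(1+|v_j(t)|)\,\delta_{x_j(t)}(\dd x)\dd t .
$$
The particles which are bad at time $t$ form a union of clusters. By the remark following Lemma \ref{Transp}, the sum of their $h_t$ is at most $e^\Theta B$. So $m$ has mass at most $Cn$ per unit time, and total mass at most $m_0:=CTn$. Likewise the velocities in $\theta[\gamma^\eps]$ are bounded by $Ca(\theta)$. Introduce the tubes
$$
U_i^c(\theta)=\{(t,x)\ /\ t(\bar\theta)<t\leq T,\ |x-\bar x_i(t)|\leq c\eps\}.
$$
By \eqref{Sweep} and Lemma \ref{Micro}, the shadow of a block $\theta$ of type (A) is at most
\begin{equation}\label{ShadA}
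C\eps\,a(\theta)\sum_im\big(U_i^2(\theta)\big)+o(1).
\end{equation}
The last term accounts for the times between the latest edges of $\theta[\gamma^\eps]$ and of $\bar\theta$.

There is nothing to prove if $n=0$. Otherwise, move the part of $m$ carried by $|x|>1/\eps$ to one auxiliary point, and add mass to this point so that the total is $m_0$. Draw $p=\lceil\eps^{-3/2}\rceil$ independent points with law $m/m_0$, and give each of them the mass $m_0/p$. By the Chernoff bound, a tube of $m$-measure at least $m_0\eps^{5/4}$ receives at least half of its measure, except with probability $\exp(-\eps^{-1/4}/8)$. The blocks of type (A) involve at most $N$ tubes, so there is a draw for which this holds for all of them.

Round the abscissas of the drawn points to multiples of $\eps$, and round their times up to multiples of $\eps^2$ or to $T$. We obtain a measure $\bar m$ of mass $m_0$, with at most $\eps^{-Cp}=e^{o(N)}$ possible values. For all these tubes,
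$$
m(U_i^2)\leq2\bar m(U_i^4)+m_0\eps^{5/4}.
$$
Since $\eps\,m_0\eps^{5/4}\leq C\eps^{1/4}$, the quantity \eqref{ShadA} is bounded by
$$
u_A(\theta):=C\eps\,a(\theta)\sum_i\bar m\big(U_i^4(\theta)\big)+o(1).
$$
Finally, Proposition \ref{Apriori} gives $\int e^{\lambda a}a\sum_i\ind_{U_i^4(\theta)}(t,x)\dd\nu\leq C\eps$ for each point $(t,x)$. Therefore $I_A\leq C\eps^2m_0+o(1)$, which concludes the proof.
\end{proof}

\subsection{The change of variables}

We first express, in terms of the frozen trees, the fact that two good clusters have not met. Let $(i,j,s)$ be a regular crossing of $\theta,\theta'\in\G$, and let $\bar s=s+o(1)$ be the time at which $\bar x_i=\bar x_j$. The set
$$
\mathfrak E=\big\{q\in\R^2\ /\ \dist\big((0,q),\R(v_i(s)-v_j(s))\big)\leq1\big\}
$$
is an ellipse of area $\pi|v_i-v_j|/|v_i^1-v_j^1|$. We say that $(\theta,y)$ and $(\theta',y')$ are \emph{in conflict} if, for some regular crossing,
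\begin{equation}\label{Conflict}
y'+\bar y_j(\bar s)-y-\bar y_i(\bar s)\in(1-\zeta)\,\eps\,\mathfrak E+\Z^2 .
\end{equation}
By Lemma \ref{Micro}, two blocks of type (G) in conflict would have overlapped, so this cannot happen. Moreover, $f_0$ is uniformly continuous on the compact subset of $\{x\neq0\}$ which contains the initial states of the trees of $\G$. The product of the $f_0/\bar f$ over the true initial states of such a block is then at most $W^+(\theta,y):=W(\theta,y)+o(1)$. We define
$$
\mathcal Z=\sum_{p\geq0}\frac{N^p}{p!}\int_{(\G\times\T^2)^p}\ind_{\text{no conflict}}\prod_{l=1}^p\big(W^+e^\Phi\big)(\theta_l,y_l)\dd\nu(\theta_l)\dd y_l .
$$

\begin{lemma}[Decoupling of the blocks]\label{Decoup}
Let $\mathcal E'\subset\mathcal E$ be the event on which $\bar\gamma$ and $n$ have given values, and a given function $u_A$ bounds the shadows of type (A). Then
$$
\mathbb E\Big[\ind_{\mathcal E'}\exp\Big(\sum_{\mathrm{(G)}}\Phi+\lambda B\Big)\Big]\leq\mathcal Z\,\exp\Big(N\big[-1+\vartheta(\eta)+I_P+I_A+o(1)\big]\Big).
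$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Decoup}]
By \eqref{Hyp}, we may integrate against $f_0^{\otimes N}$. In the blocks of type (S), (P) and (A) we bound $f_0$ by $\bar f$. Fix the partition into blocks, their types, and the graphs of the trees they carry. Fix also all the initial values $(x_i,v_i)$. The remaining variables are the initial tangential positions. We replace them by the positions of the roots (the smallest label of each tree) and by the differences $d_e\in\T^2$ along the edges. This preserves the Haar measure.

\emph{From the differences to the angles.} Fix the positions of the roots, and the chronological order $e_1,e_2,\dots$ of all the edges of all the trees. A good cluster acts on the rest of the system only through the piston, which does not feel its tangential position. When a tree becomes bad, all its edges are in the past, so its position is determined by its root and by past differences.

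It follows that $d_{e_1},\dots,d_{e_{l-1}}$ determine the whole motion before the collision $e_l$, up to translations of the clusters which are still good. In particular they determine the motion of the two clusters about to merge, and $d_{e_l}$ is their relative translation, up to a constant. For each choice of the crossing, we can then replace $d_{e_l}$ by $\omega_{e_l}$, with the Jacobian \eqref{Area}. We do so for all the edges by Fubini's theorem, starting from the last one.

The choices of the crossings are the sums over $(t_e)$ in \eqref{Nu}. The trees and the positions of the roots determine the trajectory step by step, so that different chronological orders give disjoint sets of parameters. By Lemma \ref{Macro}, each Jacobian is $\eps^2(1+o(1))$ times the corresponding factor in \eqref{Nu}.

\emph{Integration over the hidden roots.} Now fix all the trees. Call \emph{hidden} the root of a block of type (A), and the root of the second tree of a block of type (P). Fix the positions of the other roots. Each value of the hidden positions $(y_l)$ defines a motion, as follows. The trees follow their prescribed edges, and all the particles act on the piston. The bad particles follow the true dynamics among themselves. A tree with a hidden root joins them, with its partner in case (P), at its first contact of the prescribed kind after the prescribed edges. All the other contacts are ignored. For the parameters coming from $\mathcal E'$, this is the true motion.

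As long as the tree $l$ has not joined, the motion does not depend on $y_l$. Let $\Lambda_l(t)$ be the area of the set of the values of $y_l$ for which it would have joined before $t$. This function is continuous and nondecreasing, and it is determined by the past motion. On $\mathcal E'$, each tree $l$ joins at a time when $\Lambda_l\leq u_l$, where $u_l$ is the corresponding value of $u_A$ or $u_P$. We call this a success. The numbers $u_l$ do not depend on the hidden positions.

We claim that, given the motion up to a time $t$, the positions of the trees not yet joined which lead to a success have measure at most $\prod_l(u_l-\Lambda_l(t))_+$. We argue by induction on the number of these trees. Distinguishing the next tree to join, this measure is at most
$$
\sum_l\int_{s>t}\ind_{\Lambda_l(s)\leq u_l}\prod_{l'\neq l}\big(u_{l'}-\Lambda_{l'}(s)\big)_+\dd\Lambda_l(s)=-\int_{s>t}\dd\prod_l\big(u_l-\Lambda_l(s)\big)_+ ,
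$$
where the integrals are computed along the motion in which none of them joins. This proves the claim. The hidden roots thus contribute at most $\prod_lu_l$.

\emph{Summation.} The integrand is now a product over the blocks, times the indicator that no two blocks of type (G) are in conflict. The factor $e^{\lambda B}$ is the product of the $e^{\lambda a}$ over the other blocks. We insert the inequality $1\leq3\sqrt N\,e^{-N}N^N/N!$. A tree of size $k$ then carries the factor $N^k\eps^{2(k-1)}=N$. All the terms being nonnegative, we may sum over any total number of labels. The blocks of type (G) give at most $\mathcal Z$. The blocks of type (S), (P) and (A) give respectively at most $\exp(N(\vartheta(\eta)+o(1)))$, $\exp(NI_P)$ and $\exp(NI_A)$.
\end{proof}

\subsection{The cluster expansion of the good particles}

We use the following classical facts (see \cite{Ruel} and \cite{Penr}). Consider a finite measure on a set endowed with a symmetric conflict relation. For $p$ elements, let $\phi_p=\sum_g(-1)^{\#\{\text{edges of }g\}}$, where the sum runs over the connected graphs $g$ on $\{1,\dots,p\}$ whose edges are all conflicts. Then $|\phi_p|$ is at most the number of these graphs which are trees. If $\sum_p\frac1{p!}\int|\phi_p|$ is finite, the logarithm of the partition function is $\sum_{p\geq1}\frac1{p!}\int\phi_p$.

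\begin{lemma}[Limit of the partition function]\label{Mayer}
Uniformly in $\bar\gamma$, one has $N^{-1}\log\mathcal Z=\Sigma(\eta,\zeta)+o(1)$, where $\lim_{\eta\to0}\lim_{\zeta\to0}\Sigma(\eta,\zeta)=\sigma(e^\Phi)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Mayer}]
Deleting the virtual edges of a tree leaves real trees $\theta_1,\dots,\theta_p$ with the same trajectories. Conversely, a tree is obtained from $\theta_1,\dots,\theta_p$ by choosing a tree graph on $\{1,\dots,p\}$ and a crossing for each of its edges. In these variables, $\nu$ is $\frac1{p!}\prod_l\dd\nu(\theta_l)$ times the weights of the virtual edges. After integration over its angle, a virtual edge has weight $\pi|v_i-v_j|/|v_i^1-v_j^1|$, which is the area of $\mathfrak E$.

Fix $\theta_1,\dots,\theta_p\in\G$, a tree graph on $\{1,\dots,p\}$, and a regular crossing for each edge. The positions $y_1,\dots,y_p$ which realize these $p-1$ conflicts have measure $N^{1-p}(1-\zeta)^{2p-2}$ times the product of the weights. Since $W^+e^\Phi\leq e^{\lambda a}$, the series for $N^{-1}\log\mathcal Z$ is dominated by $\int e^{\lambda a}\dd\nu$, which is finite.

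For almost every $\theta_1,\dots,\theta_p$, the finitely many trees obtained by such choices satisfy Lemma \ref{Shoot}. When the $p-1$ chosen conflicts are realized, the tangential positions are within $o(1)$ of those of the corresponding tree, up to a common translation. For $r$ and $\eps$ small, \eqref{Conflict} then fails for every other regular crossing. So the sets of positions associated with different choices are disjoint, $\phi_p=(-1)^{p-1}$ on each of them, and $\phi_p=0$ elsewhere.

The functions $W$ and $\Phi$ are continuous in $y$. The former is multiplicative and the latter is additive over the real components of a tree. We apply the dominated convergence theorem along any sequence of values of $(r,\eps,\bar\gamma)$ with $r,\eps\to0$. This gives the result with
$$
\Sigma(\eta,\zeta)=\int\ind_{\text{the real components are in }\G}\ \ind_{\text{the virtual edges are regular crossings}}\ (1-\zeta)^{2p-2}e^\Phi\dd\sigma .
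$$
A second application of this theorem gives the limit of $\Sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Master}]
The event $\mathcal E$ is covered by $e^{o(N)}$ events $\mathcal E'$. On each of them, $e^{\lambda B/2}\leq e^{\lambda B}e^{-\lambda(n-1)/2}$. By Lemmas \ref{Shadow}, \ref{Decoup} and \ref{Mayer}, the contribution of $\mathcal E'$ is at most
$$
\exp\Big(N\big[\Sigma(\eta,\zeta)-1+C\vartheta(\eta)+C_\eta\zeta+o(1)\big]+\big(CT-\tfrac\lambda2\big)n\Big).
$$
The constant in front of $T$ does not depend on the cut-offs, so we can choose $T_1$ with $CT_1\leq\lambda/2$. It remains to take $\eta$, then $\zeta$, and then $r$ small enough.
\end{proof}

\subsection{The end of the proof}\label{End}

\begin{proof}[Proof of Theorem \ref{Main}]
Fix $\gamma$, $\varphi$, $t_0\in[0,T]$ and $\delta>0$. Almost every tree has no event at $t_0$. We can thus choose a neighbourhood $I$ of $t_0$ in $[0,T]$ such that $\sigma(\Phi)\leq\alpha(\langle\varphi,f^\gamma(t_0)\rangle+\delta/4)$ for all $\alpha$. Since $\sigma(1)=1$ and $|\Phi|\leq\alpha a$, we have $\sigma(e^\Phi)\leq1+\sigma(\Phi)+C\alpha^2$. For $\alpha$ small enough, this gives
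$$
\sigma(e^\Phi)-1\leq\alpha\big(\langle\varphi,f^\gamma(t_0)\rangle+\delta/2\big).
$$
Let $I'$ be a compact neighbourhood of $t_0$ contained in the relative interior of $I$. On $\mathcal E$ and for $t\in I'$, Lemma \ref{Macro} shows that the state of a particle of a block (G) is within $o(1)$ of the state, at some time of $I$, of the same particle in its tree. There are at most $B$ other particles. Hence
$$
\alpha N\sup_{t\in I'}\langle\varphi,\mu^\eps_t\rangle\leq\sum_{\mathrm{(G)}}\Phi+\frac\lambda2B+o(1)N .
$$
We apply Proposition \ref{Master} with $\kappa=\alpha\delta/8$, and the Markov inequality. For $r$ and $\eps$ small enough,
$$
\mathbb P\Big(\mathcal E\cap\Big\{\sup_{t\in I'}\langle\varphi,\mu_t^\eps\rangle>\langle\varphi,f^\gamma(t_0)\rangle+\delta\Big\}\Big)\leq e^{-\alpha\delta N/4}.
$$

The second moments of $\mu^\eps_t$ on $\mathcal E$, and those of $|f^\gamma(t)|$, are uniformly bounded. So finitely many functions $\pm\varphi$ suffice to control, with a given precision, both the distance $d$ and the momentum. Since $f^\gamma$ is weakly continuous, finitely many times $t_0$ suffice too. Set
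$$
U^\gamma(t)=\frac1M\Big(\int v^1f_0-\int v^1f^\gamma(t)\Big).
$$
This function is continuous, and the particle system conserves $MV^\eps(t)+\langle v^1,\mu_t^\eps\rangle$. We conclude that for every $\gamma\in\Gamma$ and $\delta>0$ there are $r,c>0$ such that, for $N$ large,
\begin{equation}\label{Local}
\mathbb P\Big(\mathcal E\cap\Big\{\sup_{t\leq T}\big[\,|V^\eps(t)-U^\gamma(t)|+d(\mu_t^\eps,f^\gamma(t))\,\big]>\delta\Big\}\Big)\leq e^{-cN}.
\end{equation}

Let $V$ be the velocity of the wall $\gamma$. If $f^\gamma\geq0$ and $V=U^\gamma$ almost everywhere, then $(U^\gamma,f^\gamma)\in\mathcal S$ by Proposition \ref{Formula}. In the opposite case, recall that $\mu^\eps_t\geq0$, and that $V^\eps$ is close to $V$ in $L^1$ on $\mathcal E$ when $r$ is small. For $\delta$ and $r$ small enough, the event in \eqref{Local} is then the whole of $\mathcal E$, so that $\mathbb P(\mathcal E)\leq e^{-cN}$. Covering the compact set $\Gamma$ by finitely many balls of these two kinds proves the estimate of the theorem. Not all the balls can be of the second kind, so $\mathcal S$ is not empty.
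\end{proof}

\section{The convergence of the whole sequence: a gas on one side of the piston}

When there is vacuum on one side, the piston is accelerated away from the gas, as in Lagrange's problem of interior ballistics. This convexity yields the uniqueness.

\begin{theor}[Lanford's theorem in a half-space with a recoiling wall]\label{OneSide}
In addition to \eqref{Hyp}, assume that $f_0=0$ for $x<0$. Assume that on $\{x\geq0\}$ the function $f_0$ is continuous, and Lipschitz in $(x,v^1)$ with $|\partial_xf_0|+|\partial_{v^1}f_0|\leq Ae^{-\beta|v|^2}$. Assume finally that $f_0(0,y,v)$ is even in $v^1$ and not identically zero.\\
Then, for $T$ small enough, there is exactly one solution $(V,f)$ on $[0,T]$. For every $\delta>0$ there is $c>0$ such that, for $N$ large enough,
$$
\mathbb P\Big(\sup_{0\leq t\leq T}\big[\,|V^\eps(t)-V(t)|+d(\mu_t^\eps,f(t))\,\big]>\delta\Big)\leq e^{-cN}.
$$
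\end{theor}

\begin{proof}[Proof of Theorem \ref{OneSide}]
By Theorem \ref{Main}, only the uniqueness has to be proved. In this proof the constants may depend on $f_0$, but not on $T$, which is small. We use a distance to the grazing trajectories, in the spirit of \cite{GKTT}.

\textbullet\ \emph{The frame of the piston.} Let $(V,f)$ be a solution. By \eqref{Newton}, $|\dot V|\leq C$. We use the variables $q=x-X(t)$ and $w=v^1-V(t)$, and we now write $v=(w,v^\perp)$. The operator $Q$ is unchanged.

For a given wall, the classical fixed point argument with a Gaussian weight decreasing in time (see \cite{Ukai}) applies to \eqref{Duh} for $T$ small. It shows that $f$ is determined by $V$ and vanishes for $q<0$. It also provides a representative, bounded by $Ce^{-\lambda|v|^2/2}$, which satisfies \eqref{Duh} along every characteristic. The characteristics solve $\ddot q=g$ and are reflected at $q=0$, where
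\begin{equation}\label{Press}
g(t)=-\dot V(t)=\frac2M\int_{w<0}w^2f(t,0,y,v)\dd y\dd v\geq0 .
\end{equation}
So they bounce at most once, and a characteristic arriving at the wall has not bounced before. Along it, $f$ differs from its initial value by $O(T)$. The assumptions on $f_0(0,\cdot,\cdot)$ then give $0<g_0\leq g\leq g_1$.

For $z=(q,y,v)$ at time $t$, let $P$ solve $\ddot P=g$ on $[0,t]$, with $P(t)=q$ and $\dot P(t)=w$. If $P$ has a zero $\tau$ with slope $p>0$, the backward characteristic is
\begin{equation}\label{Char}
q(s)=P(s)+2p(\tau-s)_+ .
\end{equation}
Otherwise it is $P$, and we set $\tau=p=0$. Define
$$
\rho(t,z)=\min\Big(1,\ \min_{\tau\leq s\leq t}\big(\sqrt{P(s)}+|\dot P(s)|\big)\Big).
$$
Suppose that $\rho\leq u<1$. There is then a time $s_0$ with $0\leq P(s_0)\leq u^2$ and $|\dot P(s_0)|\leq u$. Since $g_0\leq\ddot P\leq g_1$, we obtain on $[0,t]$
\begin{equation}\label{Convex}
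P\geq-Cu^2,\qquad|\dot P|\leq C\big(u+\sqrt{|P|}\big),\qquad q\leq C\big(u^2+(t-s_0)^2\big).
\end{equation}

Let us estimate the measure of $\{w\ /\ \rho\leq u\}$ for fixed $(t,q)$. If $u\geq c\sqrt q$, it is at most $Cu$ by the second inequality. If $u<c\sqrt q$ with $c$ small, the third one gives $t-s_0\geq c\sqrt q$. Increasing $w$ by $w'$ lowers $P(s_0)$ by $w'(t-s_0)$, so by the first inequality the measure is at most $Cu^2/\sqrt q$. As $\rho\geq1/2$ for $|w|\geq1$, we deduce
\begin{equation}\label{Log}
\int_{|w|\leq1}\frac{\dd w}{\rho(t,z)}\leq CL(q),\qquad L(q):=1+\log_+(1/q).
\end{equation}
Along any characteristic, $|\{s\ /\ q(s)\leq u\}|\leq C\sqrt u$ because $\ddot q\geq g_0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{IntLog}
\int_0^tL(q(s))\dd s\leq C\sqrt T .
\end{equation}

\textbullet\ \emph{The comparison of the characteristics.} Let $(\tilde V,\tilde f)$ be a second solution, written in the frame of its own piston. Suppose that $D=\sup|V-\tilde V|>0$. For $D\leq\delta\leq1$, we say that $z$ and $\tilde z$ are \emph{$\delta$-close} if they have the same $y$ and $v^\perp$, and $|q-\tilde q|+|w-\tilde w|\leq\delta$. Consider such a pair at time $t$, with $\rho=\rho(t,z)$ and $\delta/\rho\leq c_0$, where $c_0$ is a small constant. We claim that, with $\delta'=C\delta/\rho\leq1$, the two backward characteristics remain $\delta'$-close, except on a time interval of length at most $\delta'$. On this interval, $q+\tilde q+|w+\tilde w|\leq\delta'$.

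Indeed, $P$ and $\tilde P$ differ by at most $C\delta$, and so do their derivatives. This suffices if neither characteristic bounces.

Suppose first that $\delta\leq c\rho^2$ with $c$ small. At the later of the bounce times, $0\leq P\leq C\delta$. By the definition of $\rho$, both slopes are then comparable to a number $p_*\geq\rho/2$. So the other characteristic bounces within a time $C\delta/p_*$, unless the time $0$ is reached first. The two bounce slopes differ by at most $C\delta/\rho$, and the claim follows from \eqref{Char}.

Suppose now that $\delta>c\rho^2$. Then $\rho<1$ if $c_0<c$. At either bounce time $|P|\leq C\delta$, so \eqref{Convex} gives $p+\tilde p\leq C(\rho+\sqrt\delta)\leq C\delta/\rho$. The claim follows again from \eqref{Char}.

\textbullet\ \emph{The comparison of the solutions.} Let $b(t)=\frac\lambda8(2-t/T)$ and $m_t(v)=e^{-b(t)(1+|v|^2)}$. Let $K$ be the smallest constant such that
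$$
|f(t,z)-\tilde f(t,\tilde z)|\leq K\,\frac\delta{\rho(t,z)}\,m_t(v)
$$
for all $t$, all $\delta\in[D,1]$ and all $\delta$-close pairs. It is finite because $D>0$. If $\delta/\rho>c_0$, the Gaussian bounds give this inequality with a fixed constant. Otherwise, let $e(s)$ be the difference between the values of $f$ and $\tilde f$ along the two characteristics. The Lipschitz bound and the parity of $f_0$ give $|e(0)|\leq C\delta'm_0(v(0))$. On the exceptional interval, $|\dot e|\leq Cm_s$.

Outside this interval, we use the invariance of $Q$ under translations in velocity. It gives $\dot e=[Q(f,f)-Q(f^\sharp,f^\sharp)](v(s))$, where $f$ is evaluated at the position of the first characteristic and
$$
f^\sharp(u)=\tilde f\big(s,\tilde q(s),y(s),u+(\tilde w(s)-w(s))e_1\big).
$$
We have $|f-f^\sharp|(u)\leq K\delta'm_s(u)/\rho(s,q(s),u)$ and $|f|+|f^\sharp|\leq Ce^{-\lambda|u|^2/3}$.

By Carleman's representation, the gain part of $\dot e$ is bounded by
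$$
C\int|f-f^\sharp|(u)\,\frac{e^{-\lambda(v\cdot\hat n)^2/3}}{|v-u|}\dd u,\qquad\hat n=\frac{v-u}{|v-u|}.
$$
Since $|v|^2-|u|^2=2|v-u|\,v\cdot\hat n-|v-u|^2$ and $b\leq\lambda/4$, we have
$$
e^{-\lambda(v\cdot\hat n)^2/3}m_s(u)\leq m_s(v)\,e^{-b(s)|v-u|^2/4}.
$$
We integrate first in $u^\perp$, on which $\rho$ does not depend, and then we use \eqref{Log}. The gain part is thus at most $CK\delta'L(q(s))m_s$. The loss part obeys the same bound, except for a term at most $C(1+|v|)|e(s)|$. Hence
$$
|\dot e|\leq C(1+|v(s)|)|e|+CK\delta'L(q(s))\,m_s(v(s)).
$$
For $T$ small, the logarithmic derivative of $m_s(v(s))$ is larger than $C(1+|v(s)|)$. The Gr\"onwall lemma and \eqref{IntLog} then give $K\leq C+C\sqrt TK$, so that $K\leq2C$.

\textbullet\ \emph{Conclusion.} For $q=0$ and $w<0$, one has $\rho\geq\min(1,|w|)$. Take $\tilde z=z$ and $\delta=D$. Then \eqref{Press} gives $|g-\tilde g|\leq CD$, and so $D\leq CTD$. This is impossible for $T$ small. Therefore $V=\tilde V$, and then $f=\tilde f$.
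\end{proof}

\begin{remar}
Two questions are left open. With gas on both sides, the piston is accelerated towards one of the two gases, and the slow particles on that side bounce a large number of times. We do not know whether the solution is unique in that case, so that Theorem \ref{Main} identifies the limit only along subsequences. Secondly, our time of validity is short. The proof translates whole clusters, and it requires almost all of them to be finite. The methods of \cite{DeHM} go beyond this threshold in the absence of a piston, but we do not know how to combine them with the feedback of the wall.
\end{remar}

\appendix

\section{The proofs of the properties of the transport}\label{AppA}

\begin{proof}[Proof of Lemma \ref{Transp}]
The logarithmic derivative of $1+|v-Ve_1|^2$ with respect to $V$ is bounded by $1$, and \eqref{Refl} preserves the relative speed. This proves the last assertion, and shows that the velocities remain bounded along a trajectory.

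The lines $x=x_0+v^1t$ which meet the graph of $X$ are parametrized by $(\tau,v^1)\mapsto(X(\tau)-\tau v^1,v^1)$. This map is locally Lipschitz, with Jacobian $|v^1-V(\tau)|$. By the area formula, almost every line meets the wall only transversally and at continuity times of $J$. The Lebesgue measure on the incoming lines, as well as on the outgoing lines, corresponds to the flux measure, and $v^1\mapsto2V(\tau)-v^1$ preserves the latter. So the flow preserves the Lebesgue measure as long as there are finitely many bounces, and the passage from one bounce to the next preserves the flux measure.

Consider finally the first bounces of the trajectories with infinitely many bounces and with initial speed at most $R$. Their successive images are disjoint, have the same flux measure, and lie in a set of finite flux measure. This set of first bounces is therefore negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Cross}]
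On a time interval where all the paths are straight, the identity is the change of variables from the initial position of the second path to the crossing time. Its Jacobian is $|v_1^1-v_2^1|$. The same computation applies with weights, after conditioning them on the line. It also gives the bound for a fixed first path.

In general, divide $[0,T]$ into dyadic intervals, and keep on each of them only the paths which are defined and straight there. As the partition is refined, both sides increase to the quantities of the statement. For the bounces, keep on each interval the paths which are straight from its left endpoint until a bounce. We use the parametrization of the previous proof, and we conclude with Fatou's lemma.
\end{proof}

\section{The proof of the a priori bound on the trees}\label{AppB}

\begin{proof}[Proof of Proposition \ref{Apriori}]
We use a weight decreasing in time, following the idea of \cite{Ukai}. Set
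$$
b(s)=\frac\beta4e^{-J(s)}\Big(1-\frac s{2T}\Big),\qquad b_*=\frac\beta8e^{-\Theta},\qquad c=\frac{b_*}T .
$$
For a tree, write $h_i=h_s(v_i(s))$ and $H=\sum_ih_i$. One has $b\geq b_*$. By Lemma \ref{Transp}, between the edges, $bh_i$ decreases at a rate at least $ch_i$. The edges preserve $H$. Let $\mathrm G_K(s)$ be the measure
$$
\int_{k\leq K,\ t(\theta)\leq s}\sum_iw_i(s)\,\delta_{(x_i(s),v_i(s))}\dd\nu^{\gamma,\eps},\qquad w_i(s)=e^{\beta a(\theta)/4+b(s)(H+h_i)} .
$$
The density of $\mathrm G_1$ is at most $A_1=Ae^{3\beta/4}$. We prove by induction on $K$ that the density of $\mathrm G_K$ is at most $2A_1$, if $T$ is small enough.

Let $\psi\geq0$ be integrable, and set
$$
\psi_s(z)=\psi(S_{t,s}z)\exp\Big(-c\int_s^th_{s'}(S_{s',s}z)\dd s'\Big),\qquad Y(s)=\sum_i\psi_s(x_i(s),v_i(s))\,w_i(s).
$$
After the latest edge of a tree, $Y$ decreases at a rate at least $cHY$, so that
$$
Y(t)+c\int_{t(\theta)}^tHY\dd s\leq Y(t(\theta)^+).
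$$
We integrate this inequality over the trees with $k\leq K$ and $t(\theta)\leq t$. The left-hand side becomes $\langle\psi,\mathrm G_K(t)\rangle+cD_K$, where $D_K$ is the integral of $\int HY\dd s$. On the right-hand side, the trees of size one give at most $A_1\|\psi\|_{L^1}$.

We split the other trees into their parents, which have size at most $K-1$. By induction, the marginal of the parents, weighted by $e^{\beta a/4+bH}$, has a density at most $2A_1e^{-b_*h_s(v)}$. There are two kinds of terms in $Y$.
\begin{itemize}[leftmargin=*]
\item The particle $i$ is not deflected by the latest edge. Fix the parent which contains it, and integrate over the other parent with Lemma \ref{Cross}. Each particle $l$ of the first parent contributes a rate at most $CA_1h_l$. These terms give at most $CA_1D_{K-1}$.
\item The particle $i$ is deflected, and leaves the edge with velocity $v$, while its partner leaves with velocity $v_*$. We use Lemma \ref{Cross}, and we change variables from the incoming to the outgoing velocities. The product of the two weighted marginals and of $e^{bh_s(v)}$ is at most $4A_1^2e^{-bh_s(v_*)}$, by the conservation of energy. These terms give at most
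$$
CA_1^2\int_0^t\!\!\int h_s\psi_s\dd x\dd v\dd s\leq\frac{CA_1^2}c\|\psi\|_{L^1},
$$
where we used the preservation of the Lebesgue measure.
\end{itemize}
The quantity $D_{K-1}\leq D_K$ is finite by induction. If $T$ is so small that $c\geq CA_1$, the first terms are absorbed by the left-hand side. We obtain $\langle\psi,\mathrm G_K(t)\rangle\leq2A_1\|\psi\|_{L^1}$, which closes the induction.

Letting $K\to+\infty$, the marginal weighted by $e^{\beta a/4}$ is bounded by $2A_1e^{-b_*h_t(v)}$. Finally $|V|\leq\Theta$ and $H\leq e^\Theta a(\theta)$, so that $x_i(t)^2\leq Ca(\theta)$. The proposition follows for $\lambda$ small enough.
\end{proof}

\end{document}
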